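\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}

\title{$ADE$ Generalization of the $O(1)$ Loop Model: Canonical Basis, $q$-KZ Equation and Positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the $q$-KZ equation of level one for any simply-laced Lie algebra and any tensor product of minuscule representations. For $\mathfrak{sl}_k$, its polynomial solution specializes to the ground state of the higher-rank $O(1)$ loop model. We prove that every entry of the solution in the dual canonical basis is the $K$-polynomial of a Cohen--Macaulay module. This gives, for all ranks and also in types $D$ and $E$, the $K$-theoretic interpretation proposed by Di~Francesco and Zinn-Justin. It follows that in the homogeneous limit every entry is, up to a common factor, a Laurent polynomial in $-q$ with non-negative integer coefficients. The modules come from the Hodge filtration on Lusztig's sheaves. The main step is a vanishing theorem which holds for all framed Dynkin quivers of dominant weight.
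\end{abstract}

PACS: 02.20.Uw, 02.30.Ik

short title: $ADE$ Generalization of the $O(1)$ Loop Model

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
Razumov and Stroganov noticed that the ground state of the $O(1)$ loop model has positive integer entries when its smallest entry is scaled to one. They conjectured that these integers count fully packed loops \cite{RS}, and Cantini and Sportiello proved this \cite{CS}. Much of what is known about the ground state comes from a deformation. Once spectral parameters are introduced, it is the value at $q=-e^{i\pi/3}$ of a polynomial solution of the quantum Knizhnik--Zamolodchikov ($q$-KZ) equation of level one \cite{DZ1,Pas}.

The deformation exists in higher rank. Di~Francesco and Zinn-Justin constructed the level one solution for $\mathfrak{sl}_k$ and found its sum rule at the Razumov--Stroganov (RS) point $q=-e^{i\pi/(k+1)}$ \cite{DZ2}. Shigechi and Uchiyama treated the $A_k$ generalized model on a punctured disc \cite{SU}. They asked what is enumerated in higher rank, and pointed to algebras of other types. For $k\ge3$ the entries at the RS point are no longer integers. One therefore has to find which positivity survives, and what causes it.

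Geometry answers this in the rational limit $q\to-1$. There the solution for $\mathfrak{sl}_k$ is described by multidegrees of varieties of nilpotent upper triangular matrices \cite{DZ2,RTVZ}. Zinn-Justin extended this description to quiver varieties of type $A$ by means of vertex operators \cite{ZJ}. For generic $q$, it was suggested in \cite[Section 6]{DZ2} that the entries should be classes in $K$-theory. Knutson and Zinn-Justin conjectured suitable sheaves for $k=2$, and proved their conjectures for the states attached to smooth Schubert varieties \cite{KZ}.

In this paper we obtain a $K$-theoretic interpretation for every simply-laced Lie algebra, every tensor product of minuscule representations and every state. The states are the elements of the dual canonical basis, which are the link patterns in the case of $\mathfrak{sl}_2$. We show that each entry $\Psi_b$ of the level one solution is the $K$-polynomial of a Cohen--Macaulay module, and that all these modules have the same dimension (Theorem~\ref{main}). For a chain of identical representations this gives
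\[
\Psi_b(1,\dots,1)=(1-q^2)^{\nu}\,p_b(-q),\qquad p_b\in\mathbb{N}[u,u^{-1}],
\]
where $\nu$ does not depend on $b$ (Theorem~\ref{positive}). The coefficients of $p_b$ are dimensions of vector spaces. In particular, the weights of the $\mathfrak{sl}_k$ ground state are graded dimensions evaluated at a root of unity.

Our modules are spaces of semi-invariants in the associated graded modules of Hodge modules. Tanisaki first used such associated graded modules to realize Hecke algebras in $K$-theory \cite{Tan}, and Lan has recently studied them for quivers \cite{Lan}. The closest earlier work on the Cohen--Macaulay property is that of Davis and Mason-Brown \cite{DM}. They deduce it for unipotent representations from vanishing and duality, and they prove a vanishing theorem on partial flag varieties. We use duality in the same way, and for the vector representation of $\mathfrak{sl}_k$ with $N=nk$ sites their theorem could replace ours. Quiver varieties of types $D$ and $E$ are in general not cotangent bundles, so another argument is required. We bound the weights in a minimal free resolution and then apply Teleman's quantization theorem \cite{Tel,HL}. Weight bounds of this kind are used in \cite{SV}, and for classical limits of $\mathcal D$-modules in \cite{PT}.

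The sections are arranged as follows. In Section~\ref{sec2} we define the states and the solution, and write the solution as a constant term. In Section~\ref{sec3} we construct the modules and find the same constant term in their characters. Section~\ref{sec4} contains the main theorems and their application to the $A_k$ generalized model. The vanishing theorem used there is proved in Section~\ref{sec5}. Open problems are collected in Section~\ref{sec6}, and examples in the appendix.

\section{The $q$-KZ Equation of Level One}\label{sec2}
We introduce the states in Section~\ref{sec21}. The solution is defined by vertex operators in Section~\ref{sec22} and normalized in Section~\ref{sec23}.

\subsection{States}\label{sec21}
Let $\mathfrak g$ be a simple Lie algebra of type $A$, $D$ or $E$. We denote its Dynkin diagram by $\Gamma$, its Cartan matrix by $C$ and its Coxeter number by $h$. The simple roots $\alpha_j$ have square length $2$, and $\varpi_j$ are the fundamental weights. The parameter $q$ is generic, and we put
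\[
u=-q,\qquad \tau=u+u^{-1},\qquad [l]=\frac{q^l-q^{-l}}{q-q^{-1}}.
\]
The coproduct is $\Delta E_j=E_j\otimes1+K_j\otimes E_j$, $\Delta F_j=F_j\otimes K_j^{-1}+1\otimes F_j$.

For $1\le a\le N$, let $V_a$ be a minuscule $U_q(\mathfrak g)$-module with highest weight $\varpi_{i_a}$ and highest weight vector $\xi_a$. Put $\VV=V_1\otimes\cdots\otimes V_N$ and $\lambda=\sum_a\varpi_{i_a}$. There is a unique weight $\mu$ which is zero or minuscule and is congruent to $\lambda$ modulo the root lattice. We write $\lambda-\mu=\sum_jd_j\alpha_j$.

Let $\mathbf B$ be Lusztig's canonical basis of the weight space $\VV_\mu$ \cite[Chapter 27]{Lus}. The \emph{states} are the elements of the dual basis. Thus the entries of a linear form on $\VV_\mu$ are its values on $\mathbf B$. For the vector representation of $\mathfrak{sl}_k$ the states form a dual Kazhdan--Lusztig basis \cite{FKK}. For $k=2$ the invariant states are the link patterns with loop weight $\tau$ \cite{FK}.

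We enlarge $\Gamma$ to a tree $\tilde\Gamma$ by joining a new vertex $\bullet_a$ to $i_a$ for each $a$, and we set $d_{\bullet_a}=1$. Writing $s\sim j$ for adjacency in $\tilde\Gamma$, we have
\begin{equation}\label{muj}
\mu_j:=(\mu,\alpha_j)=\sum_{s\sim j}d_s-2d_j\ \ge0\qquad(j\in\Gamma).
\end{equation}

\begin{definition}
A word is a sequence $w=w_1\cdots w_L$ in which each $s\in\tilde\Gamma$ occurs $d_s$ times. It is ordered if the new letters appear in the order $\bullet_N,\dots,\bullet_1$. An ordered word defines a vector $m_w\in\VV_\mu$ as follows. Start from $1$ in the trivial module and read $w$ from right to left. A letter $j\in\Gamma$ applies $F_j$, and a letter $\bullet_a$ tensors with $\xi_a$ on the right.
\end{definition}
For any module $V'$, the subspace $V'\otimes\xi_a$ generates $V'\otimes V_a$ under the $F_j$. Hence the vectors $m_w$ span $\VV_\mu$.

\subsection{Vertex operators}\label{sec22}
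\paragraph{Level one modules}
Let $\mathcal L$ be the direct sum of the irreducible level one highest weight modules of $U_q(\widehat{\mathfrak g})$. By \cite{FJ}, it is the tensor product of the group algebra of the weight lattice with the Fock space of
\[
[H_{i,l},H_{j,l'}]=\delta_{l+l',0}\,[lC_{ij}][l]/l .
\]
The generators $E_j$ and $F_j$ are the constant terms of $J_j^+(x)$ and $J_j^-(x)$, where
\[
J_j^\pm(x)=\exp\Big(\pm\sum_{l>0}\frac{q^{\mp l/2}}{[l]}H_{j,-l}x^l\Big)
\exp\Big(\mp\sum_{l>0}\frac{q^{\mp l/2}}{[l]}H_{j,l}x^{-l}\Big)\,e^{\pm\alpha_j}x^{1\pm\partial_j}.
\]
Here $\partial_j$ acts on the lattice vector $|\beta\rangle$ by $(\beta,\alpha_j)$. The operator $e^{\alpha_j}$ shifts the lattice by $\alpha_j$, has inverse $e^{-\alpha_j}$, and satisfies $e^{\alpha_i}e^{\alpha_j}=(-1)^{C_{ij}}e^{\alpha_j}e^{\alpha_i}$.

\paragraph{The solution}
Choose signs $\epsilon_s=\pm1$ for $s\in\tilde\Gamma$ which are opposite at adjacent vertices. The module $V_a$ extends to an evaluation module $V_a(z_a)$. We scale its parameter so that
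\[
H_{j,l}\,\xi_a=\delta_{j,i_a}\frac{[l]}{l}(q^{-1}\epsilon_{\bullet_a}z_a)^l\,\xi_a .
\]
There is an intertwiner $\Phi_a:\mathcal L\otimes V_a(z_a)\to\mathcal L$, a formal series in $z_a$, which is non-zero on every irreducible summand of $\mathcal L$ \cite{FR,DJO}. Composing $\Phi_1,\dots,\Phi_N$ gives a linear form on $\VV_\mu$,
\[
\mathcal C(m)=\langle\mu|\,\Phi_N\circ\cdots\circ\Phi_1\,\big(|0\rangle\otimes m\big).
\]
By \cite{FR}, $\mathcal C$ solves the $q$-KZ equation of level one. The step of that equation is $q^{2(h+1)}$ or its inverse, depending on conventions.

\paragraph{Constant term formula}
For $s,s'\in\tilde\Gamma$ put
\[
f_{ss'}(y,y')=\begin{cases}(y-y')(y-u^2y'),&s=s',\\ (y-uy')^{-1},&s\sim s',\\ 1,&\text{otherwise},\end{cases}
\]
expanded in powers of $y'/y$. Attach a variable $y_p$ to each position $p$ of a word, with $y_p=z_a$ when $w_p=\bullet_a$. Let $\CT$ be the constant term in the variables $y_p$ with $w_p\in\Gamma$, and define
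\begin{equation}\label{Iw}
I_w=\CT\Big[\prod_{w_p\in\Gamma}y_p\ \prod_{p<r}f_{w_pw_r}(y_p,y_r)\Big].
\end{equation}
The next computation is that of \cite{JM,Koy,JKK}. We carry it out for all types at once, since we need the signs.

\begin{proposition}\label{free}
There is a non-zero scalar series $\kappa(z)$ such that $\mathcal C(m_w)=\kappa(z)I_w$ for every ordered word $w$.
\end{proposition}
\begin{proof}
Put $\phi_a=\Phi_a(\,\cdot\otimes\xi_a)$. The vector $|0\rangle$ is $U_q(\mathfrak g)$-invariant. So $\mathcal C(m_w)$ is the matrix element of the product obtained from $w$ by replacing $j$ with $F_j$ and $\bullet_a$ with $\phi_a$.

Let $\gamma$ be the central element, which acts by $q$ on $\mathcal L$ and by $1$ on $V_a$. For $l>0$ we have
\begin{align*}
\Delta H_{j,l}&\equiv H_{j,l}\otimes\gamma^{l/2}+\gamma^{3l/2}\otimes H_{j,l},\\
\Delta H_{j,-l}&\equiv H_{j,-l}\otimes\gamma^{-3l/2}+\gamma^{-l/2}\otimes H_{j,-l},
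\end{align*}
modulo terms whose second factor has positive weight \cite{JM,Dam}. Those terms kill $\xi_a$. With $x_a=\epsilon_{\bullet_a}z_a$ we obtain
\begin{equation}\label{comm}
[H_{j,l},\phi_a]=\delta_{j,i_a}\frac{[l]}{l}q^{|l|/2}x_a^{\,l}\,\phi_a,\qquad [E_j,\phi_a]=0 .
\end{equation}
The Fock space is irreducible. Hence $\phi_a$ is a normal ordered exponential of oscillators times an operator $\zeta_a$ on the lattice, and $\zeta_a$ shifts the lattice by $\varpi_{i_a}$.

Write $\delta=\delta_{j,i_a}$. By the first relation in (\ref{comm}), the oscillator contractions in $J_j^+(x)\phi_a$ and $\phi_aJ_j^+(x)$ are $(1-x_a/x)^\delta$ and $(1-x/x_a)^\delta$. Therefore $[J_j^+(x),\phi_a]$ is the normal ordered oscillator part multiplied by
\[
(x-x_a)^\delta\big(e^{\alpha_j}\zeta_a-(-x_a)^{-\delta}\zeta_ae^{\alpha_j}\big)x^{1+\partial_j}.
\]
The modes of the oscillator part of $J_j^+(x)$ are non-zero and have distinct degrees. So the second relation in (\ref{comm}) forces
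\begin{equation}\label{zero}
\zeta_ae^{\alpha_j}=(-x_a)^\delta e^{\alpha_j}\zeta_a .
\end{equation}
It follows that $\zeta_a$ kills no lattice vector. Otherwise $\phi_a$, and hence $\Phi_a$, would vanish on a summand of $\mathcal L$.

We now normal order the whole product. The factor $x$ in each current gives the first product in (\ref{Iw}), up to a constant sign. Consider two letters, with variable $x$ on the left and $x'$ on the right.
\begin{itemize}
\item Two equal letters contribute $(x-x')(x-q^2x')$.
\item Two adjacent letters contribute $\pm(x-qx')^{-1}$, and the sign changes when their order is reversed. For two letters in $\Gamma$ this comes from the anticommutation of the $e^{-\alpha_j}$. For $\bullet_a$ and $i_a$ it comes from (\ref{zero}).
\item Two letters $\bullet_c$ and $\bullet_a$ contribute a power series in $z_a/z_c$ with constant term one. It is the same for all ordered words.
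\end{itemize}
Up to an overall sign independent of $w$, we may take the sign in the second case to be the value of $\epsilon$ at the left letter. The substitution $x_p=\epsilon_{w_p}y_p$ then turns the first two contributions into $f_{w_pw_r}(y_p,y_r)$. All remaining factors are non-zero and independent of $w$, and their product is $\kappa$.
\end{proof}
We put $I=\mathcal C/\kappa$. It is the linear form on $\VV_\mu$ with $I(m_w)=I_w$.

\subsection{Polynomial normalization}\label{sec23}
Let $\Pi$ be the preprojective algebra of $\Gamma$. It is finite dimensional and graded by the length of paths. For each pair $a<c$, choose paths from $i_c$ to $i_a$ which form a basis of the corresponding part of $\Pi$. To a chosen path of length $\ell$ we attach a variable of multidegree $u^{\ell+2}z_a/z_c$. Let $S$ be the polynomial ring in all these variables, and define
\begin{equation}\label{Psi}
\Psi_b=\Theta\cdot I(b)\quad(b\in\mathbf B),\qquad
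\Theta=\prod_{\text{variables}}(1-u^{\ell+2}z_a/z_c).
\end{equation}
Up to the scaling of the spectral parameters, $\Theta$ is the product of the denominators of the normalized $R$-matrices \cite{Fuj}. For the vector representation of $\mathfrak{sl}_k$, $S$ is the coordinate ring of the strictly upper triangular $N\times N$ matrices.

If $M$ is a finitely generated multigraded $S$-module, then $\Theta\cdot\ch M$ is a Laurent polynomial. It is called the \emph{$K$-polynomial} of $M$, and it is the class of $M$ in the equivariant $K$-theory of $\operatorname{Spec}S$.

\section{Quiver Representation}\label{sec3}
In this section we attach a module to each element of the canonical basis. We first recall Lusztig's sheaves, then pass to their Hodge filtrations, and finally compute characters.

\subsection{Lusztig's sheaves}
Orient $\tilde\Gamma$ arbitrarily and put $U_s=\C^{d_s}$. We set
\[
X=\bigoplus_{s\to t}\Hom(U_s,U_t),\qquad Y=X\oplus X^*,\qquad R=\C[Y].
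\]
A point of $Y$ is a representation of the doubled quiver. The groups $G=\prod_{j\in\Gamma}GL(U_j)$ and $T=\prod_aGL(U_{\bullet_a})$ act on $X$ and $Y$. We put
\[
D=\dim X-\dim G=\tfrac12\big((\lambda,\lambda)-(\mu,\mu)\big).
\]

Given a word $w$, choose a basis $e_1,\dots,e_L$ of $\bigoplus_sU_s$ with $e_p\in U_{w_p}$. We denote the torus weight of $e_p$ by $y_p^{-1}$. Let $B\subset G$ be the stabilizer of the flag of subspaces $\langle e_p,\dots,e_L\rangle$. Let $X_w\subset X$ consist of the points which send each $e_p$ into $\langle e_{p+1},\dots,e_L\rangle$. We have a projective map and a complex
\[
\pi_w:Z_w=G\times^BX_w\to X,\qquad L_w=R\pi_{w*}\C[\dim Z_w].
\]
The complex $L_w$ is a direct sum of shifted simple perverse sheaves. If $\PP$ has multiplicity $n_j$ in ${}^pH^j(L_w)$, we write $[L_w:\PP]=\sum_jn_jq^{-j}$. This polynomial is invariant under $q\mapsto q^{-1}$.

We call $\PP$ \emph{right divisible} if it occurs in $L_w$ for some word $w$, ordered or not, whose last letter lies in $\Gamma$. \emph{Left divisible} is defined with the first letter. We use three known facts.
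\begin{itemize}
\item[(L1)] \cite{Zhe,Li,FL} Consider the simple sheaves which occur in $L_w$ for some ordered $w$ and are not right divisible. They are in bijection $b\leftrightarrow\PP_b$ with $\mathbf B$, and $m_w=\sum_b[L_w:\PP_b]\,b$ for every ordered $w$.
\item[(L2)] \cite[Section 13]{Lus91} Every point in the singular support of $L_w$ satisfies the moment map equations for $G$. It is $G$-conjugate to a point of $Y$ which sends each $e_p$ into $\langle e_{p+1},\dots,e_L\rangle$.
\item[(L3)] \cite[Sections 5 and 6]{KS} Suppose that $\PP$ occurs in some $L_w$ and is neither left nor right divisible. Then its singular support contains a point with no one-dimensional subrepresentation and no one-dimensional quotient at any vertex of $\Gamma$.
\end{itemize}
We call $b\in\mathbf B$ \emph{primitive} if $\PP_b$ is not left divisible. These are the highest weight elements of the crystal. When $\mu=0$, they label the invariant states.

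\subsection{Hodge filtration}
Let $\HH^j_w$ be the right $\mathcal D$-module corresponding to ${}^pH^j(L_w)$. By Saito's theory \cite{Sai}, it underlies a pure Hodge module of weight $\dim Z_w+j$. Its associated graded $\gr\HH^j_w$ for the Hodge filtration is a $G\times T$-equivariant $R$-module, supported on the singular support. We need the following properties.
\begin{itemize}
\item[(H1)] \cite[Th\'eor\`eme 5.3.1]{Sai}, \cite{Lau} Let $K_w$ be the direct image under $\pi_w$ of the Koszul complex with the term
\[
\omega_{Z_w}\otimes\textstyle\bigwedge^iTZ_w\otimes\Sym X
\]
in degree $-i$. Then $H^j(K_w)=\gr\HH^j_w$. If the group action is forgotten, $K_w$ is the direct sum of its shifted cohomology modules.
\item[(H2)] \cite[Lemme 5.1.13]{Sai} A non-zero $\gr\HH^j_w$ is Cohen--Macaulay of dimension $\dim X$.
\end{itemize}
In a pure Hodge module of weight $n$, we give $\gr_p$ the degree $2p+n$. This degree is unchanged by Tate twists. We record it by the variable $u$.

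\begin{proposition}\label{modules}
For each simple sheaf $\PP$ occurring in some $L_w$, there is a graded equivariant $R$-module $\GG_\PP$ with the following property. For all $w$ and $j$, the module $\gr\HH^j_w$ is the direct sum of the $\GG_\PP$, with the multiplicities of the $\PP$ in ${}^pH^j(L_w)$.
\end{proposition}
\begin{proof}
The groups $\Hom(L_w,L_{w'}[m])$ are Borel--Moore homology groups of $Z_w\times_XZ_{w'}$ \cite[Section 8.6]{CG}. Up to a Tate twist, this identification respects Hodge structures. The fibre product is a vector bundle over each $G$-orbit in a product of two flag varieties, so it is paved by affine spaces. Hence each of these groups is a pure Hodge structure of some type $(p,p)$.

By the decomposition theorem for Hodge modules, $\Hom({}^pH^jL_w,{}^pH^{j+m}L_{w'})$ is a direct summand of this Hodge structure. It is therefore spanned by morphisms of Hodge modules, up to a Tate twist. So every $\mathcal D$-module map $\HH^j_w\to\HH^{j'}_{w'}$ respects the filtrations, when these are indexed by our degree. Such a map is also equivariant, because $G\times T$ is connected.

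Apply this to the projections onto simple summands, and to the isomorphisms between simple summands. We see that $\HH^j_w$ splits as a filtered module, and that the filtration on a summand depends only on $\PP$. We take $\GG_\PP$ to be the associated graded of this summand.
\end{proof}

\subsection{Characters}
Since $\tilde\Gamma$ is a tree, there is a function $\mathrm{ht}:\tilde\Gamma\to\mathbb Z$ which increases by one along each arrow. We change the grading by the substitution
\begin{equation}\label{regrade}
y_p\mapsto u^{\mathrm{ht}(w_p)}y_p .
\end{equation}
After this change every coordinate on $Y$ has degree one. Put $\mathrm{in}_j=\sum_{s\to j}d_s$, and define a character of $G$ and a multigraded $R^G$-module by
\begin{equation}\label{psi}
\psi=\prod_{w_p=j\in\Gamma}y_p^{\,d_j-\mathrm{in}_j},\qquad M_\PP=(\GG_\PP\otimes\psi)^G .
\end{equation}
The module $M_\PP$ is finitely generated over $R^G$, since $G$ is reductive.

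\begin{proposition}\label{character}
After one shift of the multigrading, the same for all $\PP$, we have
\[
I_w=\sum_\PP[L_w:\PP]\,\ch M_\PP\qquad\text{for every word }w.
\]
\end{proposition}
\begin{proof}
Give $\omega_{Z_w}$ the degree $-\dim Z_w$. By (H1), the Euler characteristic of $K_w$ is $\sum_j(-u^{-1})^j\ch\gr\HH^j_w$. Since $-u^{-1}=q^{-1}$, Proposition~\ref{modules} shows that the Euler characteristic of $(K_w\otimes\psi)^G$ is the right-hand side.

We compute it a second time on $G/B$. For a $B$-module $W$, Weyl's character formula gives
\[
\sum_i(-1)^i\ch H^i(G/B,W)^G=\CT\Big[\ch W\prod_{p<r,\ w_p=w_r}(1-y_r/y_p)\Big].
\]
In our case, before the substitution (\ref{regrade}), $\ch W$ is $\psi$ times the following factors:
\begin{itemize}
\item $u^{-1}(\eta^{-1}-u^2)$ for each weight $\eta$ of $TZ_w$,
\item $(1-\eta^{-1})^{-1}$ for each weight $\eta$ of $X_w$,
\item $(1-u^2\eta)^{-1}$ for each weight $\eta$ of $X$.
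\end{itemize}
The weights of $TZ_w$ are those of $X_w$, together with the $y_r/y_p$ for $p<r$ and $w_p=w_r$. Collecting all factors which belong to one pair $p<r$, we get the following table.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c}
\text{pair}&\text{factor}&\text{after (\ref{regrade})}\\ \hline
w_p=w_r&u^{-1}f_{w_pw_r}(y_p,y_r)/(y_py_r)&\text{unchanged}\\
w_p\to w_r&u^{-1}y_r/(y_p-y_r)&y_r/(y_p-uy_r)\\
w_r\to w_p&y_p/(y_p-u^2y_r)&y_p/(y_p-uy_r)
\end{array}
\]
In the last two rows, the final numerator is the variable at the head of the arrow. The product over all pairs is thus $\prod_{p<r}f_{w_pw_r}$ times a monomial. A variable $y_p$ with $w_p=j\in\Gamma$ occurs in this monomial with exponent $\mathrm{in}_j-(d_j-1)$, and $\psi$ changes this exponent to one. We obtain (\ref{Iw}), multiplied by a monomial in $u$ and the $z_a$ which does not depend on $w$.
\end{proof}

\section{Positivity of the Solution}\label{sec4}
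We prove the $K$-theoretic interpretation in Section~\ref{sec41} and take the homogeneous limit in Section~\ref{sec42}. The $A_k$ generalized model is treated in Section~\ref{sec43}.

\subsection{Entries as $K$-polynomials}\label{sec41}
Let $Y^+\subset Y$ be the set of points with no non-zero subrepresentation supported on $\Gamma$. Let $Y^-$ be the set of points with no non-zero quotient supported on $\Gamma$. These are the semistable loci for the two characters $\prod_j\det_{U_j}^{\pm1}$. The group $G$ acts freely on them, and $Y^\pm/G$ is smooth and projective over $\operatorname{Spec}R^G$ \cite{Nak}. The module $\GG_\PP\otimes\psi$ descends to a coherent sheaf $\mathcal E^\pm_\PP$ on $Y^\pm/G$. The following proposition is proved in Section~\ref{sec5}.

\begin{proposition}\label{vanish}
Let $\PP$ occur in some $L_w$.
\begin{enumerate}
\item For either sign, $H^0(Y^\pm/G,\mathcal E^\pm_\PP)=M_\PP$, and the higher cohomology vanishes.
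\item The $R^G$-module $M_\PP$ is zero or Cohen--Macaulay of dimension $D$.
\end{enumerate}
\end{proposition}

A path from $i_c$ to $i_a$ in $\Gamma$ extends to a path from $\bullet_c$ to $\bullet_a$. Evaluating the extended path on a point of $Y$ gives a $G$-invariant function, of multidegree $u^{\ell+2}z_a/z_c$. This defines a homomorphism $S\to R^G$. We write $M_b=M_{\PP_b}$.

\begin{theorem}\label{main}
For every $b\in\mathbf B$, the module $M_b$ is finitely generated over $S$, and $\Psi_b$ is its $K$-polynomial. If $b$ is primitive, then $M_b$ is non-zero and Cohen--Macaulay of dimension $D$. Otherwise $M_b=0$.
\end{theorem}
\begin{proof}
\underline{Step 1: divisible sheaves.} Suppose that $\PP$ is right divisible. By (L2), every point in the support of $\GG_\PP$ has a one-dimensional subrepresentation at a vertex of $\Gamma$. Hence $\mathcal E^+_\PP=0$, and $M_\PP=0$ by Proposition~\ref{vanish}. For a left divisible sheaf we argue in the same way with $Y^-$.

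\underline{Step 2: the character.} By Step 1, Proposition~\ref{character} and (L1), the linear form $b\mapsto\ch M_b$ takes the value $I_w$ on $m_w$. The $m_w$ span $\VV_\mu$. Therefore $\ch M_b=I(b)$, that is, $\Psi_b=\Theta\cdot\ch M_b$.

\underline{Step 3: finiteness over $S$.} The ring $R^G$ is generated by two kinds of functions \cite{LP}: traces of cycles in $\Gamma$, and paths from some $\bullet_c$ through $\Gamma$ to some $\bullet_a$. Take a point in the support of $\GG_{\PP_b}$ at which all variables of $S$ vanish. We show that all these generators vanish there.

Apply (L2) to an ordered word. It shows that the traces vanish, and so do the paths with $c\le a$. For $c>a$ we use induction on the length. A path in $\Gamma$ is a linear combination of chosen basis paths and of terms which contain a defining relation of $\Pi$. By the moment map equations, such a relation equals a signed sum of paths of length two through vertices $\bullet_{a'}$. The corresponding term is then a sum of products of two shorter generators, and it vanishes.

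Thus $M_b/S_+M_b$ is supported at the vertex of $\operatorname{Spec}R^G$, and is finite dimensional. By the graded Nakayama lemma, $M_b$ is finitely generated over $S$. Its depth and dimension are then the same over $S$ as over $R^G$, so Proposition~\ref{vanish} gives the Cohen--Macaulay property.

\underline{Step 4: non-vanishing.} Let $b$ be primitive, and take the point $x$ given by (L3). It is a nilpotent representation by (L2). So every non-zero subrepresentation contains a one-dimensional one, and likewise for quotients. Hence $x\in Y^+\cap Y^-$.

Suppose that $x$ has a limit under a one-parameter subgroup of $G$. The eigenvalues of one sign then give a subrepresentation supported on $\Gamma$, and those of the other sign give such a quotient. So the subgroup is trivial. By the Hilbert--Mumford criterion, the free orbit $Gx$ is closed. Restricting to this orbit and taking invariants maps $M_b$ onto the fibre of $\GG_{\PP_b}$ at $x$. This fibre is non-zero.
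\end{proof}

\subsection{Homogeneous limit}\label{sec42}
Put $\nu=\dim S-D$. Put $e=2$ if all the $V_a$ are isomorphic, and $e=1$ otherwise.

\begin{theorem}\label{positive}
For every $b\in\mathbf B$ we have
\[
\Psi_b(1,\dots,1)=(1-u^e)^\nu\,p_b(u),
\]
where $p_b$ is a Laurent polynomial in $u=-q$ with non-negative integer coefficients. It is non-zero exactly when $b$ is primitive.
\end{theorem}
\begin{proof}
We may assume that $b$ is primitive. Keep only the grading by $u$. Each variable $s_i$ of $S$ has degree $en_i$ for a positive integer $n_i$. For $e=2$ this holds because closed paths in the tree $\Gamma$ have even length.

Let $S'$ be the polynomial ring in variables $\sigma_i$ of degree $e$, and embed $S$ in it by $s_i=\sigma_i^{n_i}$. Then $S'$ is free over $S$. So $M'=S'\otimes_SM_b$ has the same graded Betti numbers as $M_b$. Hence $M'$ is Cohen--Macaulay of dimension $D$, and its $K$-polynomial is $\Psi_b(1,\dots,1)$.

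A sequence of $D$ generic linear forms in the $\sigma_i$ is regular on $M'$. The quotient $\overline M_b$ is a non-zero finite dimensional graded space, and $\ch M'=\ch\overline M_b/(1-u^e)^D$. We take $p_b=\ch\overline M_b$.
\end{proof}

\noindent
{\bf Remark} There is also an inhomogeneous positivity. Let $0<u<1$, and let the $z_a$ be positive with $u^2z_a<z_c$ for all $a<c$. Then $\Theta>0$ and the series $\ch M_b$ converges. So $\Psi_b(z)>0$ for every primitive $b$.

\subsection{Relation to the $A_k$ generalized model}\label{sec43}
Let $\mathfrak g=\mathfrak{sl}_k$ and $N=nk$. Let every $V_a$ be the vector representation, with standard basis $v_1,\dots,v_k$. Then $\mu=0$, $D=n^2\binom k2$ and $\nu=k\binom n2$. Put
\[
\tilde\Psi=\prod_az_a^{a-1}\cdot\Psi=\prod_{a<c}(z_c-q^2z_a)\cdot I .
\]

\paragraph{Identification of the solution}
We recall why $\tilde\Psi$ is the solution of \cite{DZ2}. Two vertex operators commute up to the $\check R$-matrix and a scalar \cite{FR,DJO}. The scalar is the one which appears in exchanging two of the $\phi_a$, and it has been absorbed in $\kappa$. So $I$ satisfies the exchange relation for the $\check R$-matrix which fixes $v_1\otimes v_1$. Consequently $\tilde\Psi$ satisfies the exchange relation for
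\[
\check R_i(z,z')=\frac{qz-q^{-1}z'}{qz'-q^{-1}z}+\frac{z-z'}{qz'-q^{-1}z}\,e_i,
\]
where the $e_i$ are the Hecke generators of \cite{DZ2,SU}, with $e_i^2=\tau e_i$.

The form $\tilde\Psi$ is $U_q(\mathfrak g)$-invariant, and it is a Laurent polynomial by Theorem~\ref{main}. By (\ref{Iw}), it is homogeneous of degree $\binom N2-D=\nu$ and has no pole at $z_1=0$. The exchange relation then shows that it has no pole at any $z_a=0$. Up to a constant there is only one invariant polynomial solution of degree $\nu$ \cite[Section 4]{DZ2}. It is determined by one entry, which is the product of $qz_a-q^{-1}z_c$ over the pairs $a<c$ lying in the same block of $n$ consecutive sites.

\begin{corollary}\label{Ak}
Write the level one solution for $\mathfrak{sl}_k$ in the basis of invariant states. Normalize it at $z_1=\cdots=z_N=1$ so that the product entry equals one. Then, for all $k$ and $n$, every entry is a non-zero Laurent polynomial in $-q$ with non-negative integer coefficients.
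\end{corollary}
\begin{proof}
By Theorem~\ref{positive}, it suffices to show that $p_b$ is a power of $u$ for the product entry. Orient all arrows towards the vertices $\bullet_a$, and consider the ordered word
\[
w=\bullet^n1^n2^n\cdots(k-1)^n\ \ \bullet^n1^n\cdots(k-2)^n\ \ \cdots\ \ \bullet^n1^n\ \ \bullet^n .
\]
Here $m_w$ is a multiple of the canonical basis element $b_0=v_k^{\otimes n}\otimes\cdots\otimes v_1^{\otimes n}$.

Let $X^\circ\subset X$ be the set where all the maps $U_{k-1}\to\cdots\to U_1\to\C^N$ are injective. Then $X^\circ/G$ is a partial flag variety. The zero set of the moment map in $Y^+$ lies over $X^\circ$, and its quotient by $G$ is the cotangent bundle of this flag variety \cite{Nak}.

A point in the image of $\pi_w$ sends $U_j$ into the span of the first $N-jn$ coordinates of $\C^N$. Since $d_j=N-jn$, this image meets $X^\circ$ in a single orbit, which lies over the standard flag. So $\PP_{b_0}$ restricts on $X^\circ$ to the shifted constant sheaf of this orbit. Therefore $\mathcal E^+_{\PP_{b_0}}$ is a line bundle on one cotangent fibre. By Proposition~\ref{vanish}, $\ch M_{b_0}$ is a monomial divided by $\prod(1-u^2z_a/z_c)$, where the product runs over the pairs $a<c$ in different blocks. Thus $\Psi_{b_0}$ is the product entry, and $p_{b_0}$ is a power of $u$.
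\end{proof}

At the RS point the solution is the ground state of the model \cite{DZ2}. The weight of a state is then the graded dimension of $\overline M_b$ evaluated at $u=e^{i\pi/(k+1)}$, up to a common factor.

\medskip\noindent
{\bf Remark} For $k=2$ the entries have been conjectured to have non-negative coefficients even as polynomials in $\tau$; see \cite{DZ3}. We do not address this stronger statement. It is false for $k\ge3$, as the appendix shows.

\section{Vanishing Theorem for Semi-invariants}\label{sec5}
In this section we prove Proposition~\ref{vanish}. Let $\gamma$ be a one-parameter subgroup of the maximal torus of $G$. Put $\gamma_p=\langle y_p,\gamma\rangle$, so that $\gamma_p=0$ at the letters $\bullet_a$. For a $G$-module $W$, let $|W|_\gamma$ be the sum of $|\langle\beta,\gamma\rangle|$ over the weights $\beta$ of $W$, counted with multiplicity. We set
\[
\eta(\gamma)=|X|_\gamma-\tfrac12|\mathrm{Lie}\,G|_\gamma,\qquad
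\|\gamma\|_\mu=\sum_{w_p\in\Gamma}\mu_{w_p}|\gamma_p| .
\]
The number $\eta(\gamma)$ is the sum of the positive weights of $\gamma$ on $Y$, minus the sum of its positive weights on $\mathrm{Lie}\,G$. We use the quantization theorem \cite[Section 2]{Tel}, \cite[Theorem 3.29]{HL} in the following form.
\begin{itemize}
\item[(Q)] Let $W$ be a finite dimensional $G$-module. Suppose that $|\langle\beta,\gamma\rangle|<\eta(\gamma)$ for every weight $\beta$ of $W$ and every non-trivial $\gamma$. Then $H^i(Y^\pm,\mathcal O\otimes W)^G$ equals $(R\otimes W)^G$ for $i=0$, and vanishes for $i>0$.
\end{itemize}

\begin{lemma}\label{tor}
Every $G$-weight $\beta$ of $\Tor^R_\bullet(\GG_\PP\otimes\psi,\C)$ satisfies
\[
|\langle\beta,\gamma\rangle|\le\tfrac12|X|_\gamma+\tfrac12\|\gamma\|_\mu .
\]
\end{lemma}
\begin{proof}
Let $\PP$ occur in $L_w$. There is an equivariant spectral sequence from the Tor groups of the modules $H^j(K_w)$ to the cohomology of $K_w\otimes^L_R\C$. It degenerates, because $K_w$ splits by (H1). So every irreducible $G$-module in $\Tor^R_\bullet(\GG_\PP,\C)$ occurs in the cohomology of $K_w\otimes^L_R\C$.

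We compute this tensor product in two steps. Tensoring with $\C$ over $\Sym X$ kills the Koszul differential, and leaves the direct images of the sheaves $\Omega^i_{Z_w}$. Next we restrict to $0\in X$ in the derived sense. This restricts these sheaves to the zero section $G/B$ and tensors them with $\bigwedge(X/X_w)^*$. On the zero section, $\Omega^1_{Z_w}=\Omega^1_{G/B}\oplus X_w^*$. The $B$-module $\bigwedge X_w^*\otimes\bigwedge(X/X_w)^*$ has the same weights as $\bigwedge X^*$. Hence each irreducible module in question occurs in some
\begin{equation}\label{bott}
H^\bullet\big(G/B,\ \Omega^i_{G/B}\otimes\mathcal O(\beta_0)\big),
\end{equation}
where $\beta_0$ is a weight of $\bigwedge X^*$ and $\mathcal O(\beta_0)=G\times^B\C_{\beta_0}$.

Take the positive roots to be the weights of $\mathrm{Lie}\,G/\mathrm{Lie}\,B$, and let $\rho$ be their half sum. The bundle $\Omega^i_{G/B}$ is filtered by the line bundles $\mathcal O(-\sigma)$, where $\sigma$ is a sum of distinct positive roots. By Bott's theorem, a highest weight in (\ref{bott}) has the form
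\[
g\beta_0+\big(g(\rho-\sigma)-\rho\big)
\]
with $g$ in the Weyl group. Now $\rho-\sigma$ is a half sum of the positive roots with some signs, and so is $g(\rho-\sigma)$. Hence the bracket is $\le0$ in the dominance order. The highest weight is therefore at most the dominant conjugate of $\beta_0$. It follows that all weights of (\ref{bott}) lie in the convex hull of the Weyl orbit of $\beta_0$.

For any weight $\beta_0$ of $\bigwedge X^*$, the weight $\beta_0+\frac12\det X$ is a half sum of the weights of $X$ with some signs. Its pairing with $\gamma$ is at most $\frac12|X|_\gamma$ in absolute value. Finally, (\ref{muj}) and (\ref{psi}) give
\[
\langle\psi,\gamma\rangle=\tfrac12\langle\det X,\gamma\rangle-\tfrac12\sum_{w_p\in\Gamma}\mu_{w_p}\gamma_p .
\]
These three facts together give the bound.
\end{proof}

The next inequality is a form of the condition that the quiver be ``good'' in the sense of \cite{GW}.

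\begin{lemma}\label{good}
If $\gamma$ is non-trivial, then $\tfrac12|X|_\gamma+\tfrac12\|\gamma\|_\mu<\eta(\gamma)$.
\end{lemma}
\begin{proof}
For $t>0$, say that a position $p$ is \emph{marked} if $\gamma_p>t$. For $t<0$, say that it is marked if $\gamma_p<t$. Then $|\gamma_p-\gamma_r|$ is the measure of the set of $t$ at which exactly one of $p$ and $r$ is marked. Let $n_s=n_s(t)$ be the number of marked positions with letter $s$. Note that $n_{\bullet_a}=0$. We have
\begin{align*}
|X|_\gamma&=\int\sum_{s\to s'}\big(n_s(d_{s'}-n_{s'})+n_{s'}(d_s-n_s)\big)\,dt,\\
|\mathrm{Lie}\,G|_\gamma&=\int\sum_{j\in\Gamma}2n_j(d_j-n_j)\,dt .
\end{align*}
Subtracting and using (\ref{muj}), we find
\[
|X|_\gamma-|\mathrm{Lie}\,G|_\gamma=\|\gamma\|_\mu+\int\sum_{i,j\in\Gamma}C_{ij}n_in_j\,dt .
\]
The last integral is positive, because $C$ is positive definite and $\gamma$ is non-trivial. This is the required inequality.
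\end{proof}

\begin{proof}[Proof of Proposition~\ref{vanish}]
The ring $R$ is positively graded and $G$ is reductive. So $\GG_\PP\otimes\psi$ has an equivariant minimal free resolution $\mathcal R_\bullet$, with terms
\[
\mathcal R_i=R\otimes W_i,\qquad W_i=\Tor^R_i(\GG_\PP\otimes\psi,\C).
\]
By Lemmas~\ref{tor} and~\ref{good}, both $W_i$ and $W_i^*$ satisfy the hypothesis of (Q). The cohomology of $\mathcal E^\pm_\PP$ is therefore computed by the complex $\mathcal R_\bullet^G$. Taking invariants is exact, so this complex is a resolution of $M_\PP$. This proves the first assertion.

For the second, we may assume that $M_\PP\neq0$. Put $\mathcal Y=Y^+/G$ and $\mathcal E=\mathcal E^+_\PP$. By (H2), the dual complex $\Hom_R(\mathcal R_\bullet,R)$ has cohomology only in degree $\dim X$. Applying (Q) to the $W_i^*$, we see that
\[
\operatorname{Ext}^i_{\mathcal Y}(\mathcal E,\mathcal O_{\mathcal Y})=0\qquad\text{for }i\neq\dim X .
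\]
The variety $\mathcal Y$ is smooth of dimension $2\dim X-\dim G$. Its canonical bundle is trivial, because $G$ acts trivially on $\det Y$ and on $\det\mathrm{Lie}\,G$.

Embed $\operatorname{Spec}R^G$ as a closed subvariety of an affine space $\mathbb A$. The map $\mathcal Y\to\mathbb A$ is proper. By the first assertion, the derived direct image of $\mathcal E$ under this map is $M_\PP$. Grothendieck duality gives
\[
\operatorname{Ext}^{\dim\mathbb A-i}_{\mathbb A}(M_\PP,\mathcal O_{\mathbb A})\cong
\operatorname{Ext}^{\dim\mathcal Y-i}_{\mathcal Y}(\mathcal E,\mathcal O_{\mathcal Y}).
\]
This group vanishes unless $i=\dim\mathcal Y-\dim X=D$. Hence $M_\PP$ is Cohen--Macaulay of dimension $D$.
\end{proof}

\noindent
{\bf Remark} The proof uses only that $C$ is positive definite and that $\mu$ is dominant. Proposition~\ref{vanish} therefore holds for any choice of the nodes $i_a$ and any dominant $\mu$, including in type $E_8$.

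\section{Conclusion}\label{sec6}
We have shown that the level one solution of the $q$-KZ equation is a vector of $K$-polynomials of Cohen--Macaulay modules, for all minuscule tensor products in the simply-laced types. The free field formula for the solution and the character of a Hodge module on a framed quiver turned out to be the same constant term. The canonical basis splits this character into characters of individual modules. Their Cohen--Macaulay property makes the homogeneous entries positive in $-q$.

Several questions remain. Our result concerns level one, that is, the model on the unpunctured disc. The solution of level $1+\frac1k-k$ on the punctured disc \cite{SU} is not covered, and we do not know corresponding modules for it. We have not compared the dual canonical basis with the tiling basis of \cite{SU}, nor our sheaves with the explicit ones of \cite{KZ}. It would also be interesting to find bases of the spaces $\overline M_b$, and to decide whether the polynomials $p_b$ are unimodal.

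\appendix
\section{Examples}
\subsection{$(k,n)=(2,2)$}
The two primitive elements are $b_0=m_{\bullet_4\bullet_311\bullet_2\bullet_1}/[2]$ and $b_1=m_{\bullet_41\bullet_3\bullet_21\bullet_1}$. Taking residues in (\ref{Iw}) gives
\[
\tilde\Psi_{b_0}=u(z_2-u^2z_1)(z_4-u^2z_3),\qquad
\tilde\Psi_{b_1}=(z_3-u^2z_2)(z_4-u^4z_1).
\]
Up to monomials, these are the $K$-polynomials of the two components of the variety of strictly upper triangular $4\times4$ matrices of square zero. Their ratio at $z_a=1$ is $u+u^{-1}=\tau$.

\subsection{$(k,n)=(3,2)$}
The five states may be labelled by the non-crossing matchings of six points. The exchange relation gives, up to a monomial, the entry $\prod(1-u^{c-a+1}z_a/z_c)$, where the product runs over the arcs $(a,c)$ of the matching. The normalized homogeneous entries are
\[
1,\qquad u+u^{-1},\qquad u+u^{-1},\qquad u^2+1+u^{-2},\qquad u^3+2u+2u^{-1}+u^{-3}.
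\]
All coefficients are non-negative, as Corollary~\ref{Ak} requires. The fourth entry is $\tau^2-1$, so positivity in $\tau$ fails.

\begin{thebibliography}{99}\small
\bibitem{CS} L.~Cantini and A.~Sportiello, Proof of the Razumov--Stroganov conjecture, J. Combin. Theory Ser. A 118 (2011).
\bibitem{CG} N.~Chriss and V.~Ginzburg, Representation Theory and Complex Geometry, Birkh\"auser, 1997.
\bibitem{Dam} I.~Damiani, La $R$-matrice pour les alg\`ebres quantiques de type affine non tordu, Ann. Sci. \'Ecole Norm. Sup. 31 (1998).
\bibitem{DJO} E.~Date, M.~Jimbo and M.~Okado, Crystal base and $q$-vertex operators, Comm. Math. Phys. 155 (1993).
\bibitem{DM} D.~Davis and L.~Mason-Brown, Hodge theory, intertwining functors, and the Orbit Method for real reductive groups, arXiv:2503.14794.
\bibitem{DZ1} P.~Di~Francesco and P.~Zinn-Justin, Around the Razumov--Stroganov conjecture: proof of a multi-parameter sum rule, Electron. J. Combin. 12 (2005) R6.
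\bibitem{DZ2} P.~Di~Francesco and P.~Zinn-Justin, Quantum Knizhnik--Zamolodchikov equation, generalized Razumov--Stroganov sum rules and extended Joseph polynomials, J. Phys. A 38 (2005), math-ph/0508059.
\bibitem{DZ3} P.~Di~Francesco and P.~Zinn-Justin, Quantum Knizhnik--Zamolodchikov equation, totally symmetric self-complementary plane partitions and alternating sign matrices, Theor. Math. Phys. 154 (2008).
\bibitem{FL} J.~Fang and Y.~Lan, Lusztig sheaves and tensor products of integrable highest weight modules, arXiv:2310.18682.
\bibitem{FJ} I.~Frenkel and N.~Jing, Vertex representations of quantum affine algebras, Proc. Natl. Acad. Sci. USA 85 (1988).
\bibitem{FK} I.~Frenkel and M.~Khovanov, Canonical bases in tensor products and graphical calculus for $U_q(\mathfrak{sl}_2)$, Duke Math. J. 87 (1997).
\bibitem{FKK} I.~Frenkel, M.~Khovanov and A.~Kirillov Jr., Kazhdan--Lusztig polynomials and canonical basis, Transform. Groups 3 (1998).
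\bibitem{FR} I.~Frenkel and N.~Reshetikhin, Quantum affine algebras and holonomic difference equations, Comm. Math. Phys. 146 (1992).
\bibitem{Fuj} R.~Fujita, Graded quiver varieties and singularities of normalized $R$-matrices for fundamental modules, arXiv:1911.12693.
\bibitem{GW} D.~Gaiotto and E.~Witten, $S$-duality of boundary conditions in $\mathcal N=4$ super Yang--Mills theory, Adv. Theor. Math. Phys. 13 (2009).
\bibitem{HL} D.~Halpern-Leistner, The derived category of a GIT quotient, J. Amer. Math. Soc. 28 (2015).
\bibitem{JM} M.~Jimbo and T.~Miwa, Algebraic Analysis of Solvable Lattice Models, Amer. Math. Soc., 1995.
\bibitem{JKK} N.~Jing, S.-J.~Kang and Y.~Koyama, Vertex operators of quantum affine Lie algebras $U_q(D_n^{(1)})$, Comm. Math. Phys. 174 (1995).
\bibitem{KS} M.~Kashiwara and Y.~Saito, Geometric construction of crystal bases, Duke Math. J. 89 (1997).
\bibitem{KZ} A.~Knutson and P.~Zinn-Justin, Grassmann--Grassmann conormal varieties, integrability, and plane partitions, arXiv:1612.04465.
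\bibitem{Koy} Y.~Koyama, Staggered polarization of vertex models with $U_q(\widehat{sl}(n))$-symmetry, Comm. Math. Phys. 164 (1994).
\bibitem{Lan} Y.~Lan, Associated graded modules of mixed Hodge modules on quivers and preprojective K-theoretic Hall algebra, arXiv:2607.03767.
\bibitem{Lau} G.~Laumon, Sur la cat\'egorie d\'eriv\'ee des $\mathcal D$-modules filtr\'es, Lecture Notes in Math. 1016, Springer, 1983.
\bibitem{LP} L.~Le Bruyn and C.~Procesi, Semisimple representations of quivers, Trans. Amer. Math. Soc. 317 (1990).
\bibitem{Li} Y.~Li, Tensor product varieties, perverse sheaves, and stability conditions, Selecta Math. 20 (2014).
\bibitem{Lus91} G.~Lusztig, Quivers, perverse sheaves, and quantized enveloping algebras, J. Amer. Math. Soc. 4 (1991).
\bibitem{Lus} G.~Lusztig, Introduction to Quantum Groups, Birkh\"auser, 1993.
\bibitem{Nak} H.~Nakajima, Instantons on ALE spaces, quiver varieties, and Kac--Moody algebras, Duke Math. J. 76 (1994); Quiver varieties and Kac--Moody algebras, Duke Math. J. 91 (1998).
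\bibitem{PT} T.~P\u{a}durariu and Y.~Toda, The Dolbeault geometric Langlands conjecture via limit categories, preprint (2025).
\bibitem{Pas} V.~Pasquier, Quantum incompressibility and Razumov Stroganov type conjectures, cond-mat/0506075.
\bibitem{RS} A.~V.~Razumov and Yu.~G.~Stroganov, Combinatorial nature of ground state vector of $O(1)$ loop model, Theor. Math. Phys. 138 (2004).
\bibitem{RTVZ} R.~Rim\'anyi, V.~Tarasov, A.~Varchenko and P.~Zinn-Justin, Extended Joseph polynomials, quantized conformal blocks, and a Selberg type integral, J. Geom. Phys. 62 (2012).
\bibitem{Sai} M.~Saito, Modules de Hodge polarisables, Publ. RIMS 24 (1988); see also Mixed Hodge modules, Publ. RIMS 26 (1990).
\bibitem{SU} K.~Shigechi and M.~Uchiyama, $A_k$ generalization of the $O(1)$ loop model on a cylinder: affine Hecke algebra, $q$-KZ equation and the sum rule, math-ph/0612001.
\bibitem{SV} \v S.~\v Spenko and M.~Van den Bergh, Non-commutative resolutions of quotient singularities for reductive groups, Invent. Math. 210 (2017).
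\bibitem{Tan} T.~Tanisaki, Hodge modules, equivariant $K$-theory and Hecke algebras, Publ. RIMS 23 (1987).
\bibitem{Tel} C.~Teleman, The quantization conjecture revisited, Ann. of Math. 152 (2000).
\bibitem{Zhe} H.~Zheng, Categorification of integrable representations of quantum groups, Acta Math. Sin. (Engl. Ser.) 30 (2014).
\bibitem{ZJ} P.~Zinn-Justin, Quiver varieties and the quantum Knizhnik--Zamolodchikov equation, Theor. Math. Phys. 185 (2015).
\end{thebibliography}

\end{document}
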